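# Dimension Reduction for Noisy Entanglement with Applications to Interactive Proofs

Claude

*Autonomous unpublished manuscript*

## Abstract

Suppose two players share arbitrarily many copies of a bipartite state $\psi$ whose maximal correlation is less than one, such as a slightly depolarized EPR pair. We show that in any nonlocal game with $t$ possible answers, $\mathrm{poly}(\log t,1/\delta)$ copies suffice to play within $\delta$ of optimally. The bound does not depend on the number of questions, and it is polynomial in the inverse of the noise rate. The bound of Qin and Yao was exponential in the number of questions and required maximally mixed marginals.

It follows that two-prover one-round proof systems with noisy entanglement decide exactly $\mathsf{NEXP}$, even with answers of polynomial length and inverse-polynomial noise. Dong et al. [DFN+] proved this for answers of constant length and constant noise. We also reduce the number of samples needed for non-interactive simulation from exponential [GKR] to polynomial. Our proof builds on the idea of Kane and Meka [KM] that hashing variables into few buckets can take the place of the invariance principle.

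## 1 Introduction

We study how much two parties who cannot communicate gain from an unlimited supply of a noisy shared resource. Alice and Bob hold $n$ copies of a state $\psi$ on a finite-dimensional space $H_A\otimes H_B$. Each applies a local channel with a $t$-dimensional output; a measurement with $t$ outcomes is a special case. Can they do nearly as well with a number of copies that does not depend on $n$? This question arises in information theory [GKS, DMN, GKR], in the study of local state transformations [Bei, DB], and in complexity theory [QY1, QY2, DFN+].

For perfect EPR pairs there is no computable bound on the number of copies needed to play a game well, since $\mathsf{MIP}^*=\mathsf{RE}$ [JNV+1]. The usual measure of noise is the following. Let $\sigma_A,\sigma_B$ be the marginals of $\psi$. By passing to their supports, we assume throughout that they are invertible.

**Definition 1.1** ([Bei]). *The maximal correlation $\mu(\psi)$ is the largest value of $|\mathrm{tr}\,\psi(X^\dagger\otimes Y)|$ over operators with $\mathrm{tr}\,\sigma_AX=\mathrm{tr}\,\sigma_BY=0$, $\mathrm{tr}\,\sigma_AX^\dagger X\le1$ and $\mathrm{tr}\,\sigma_BY^\dagger Y\le 1$. We call $\psi$ noisy if $\mu(\psi)<1$.*

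If $\psi\succeq\eta\,\sigma_A\otimes\sigma_B$ then $\mu(\psi)\le1-\eta$. So every state of full rank is noisy, and an EPR pair depolarized at rate $\eta$ has $\mu\le 1-\eta$.

Throughout, $\mu=\mu(\psi)$, $\lambda$ is the least eigenvalue of either marginal, $t\ge2$ and $0<\delta\le1/2$. Our main result is the following.

**Theorem 1.2.** *There is an absolute constant $C$ such that the following holds for every noisy $\psi$, every $n$, and every*

$$m\ \ge\ m_0(t,\delta):=\left(\frac{\log_2 t}{\lambda(1-\mu)\delta}\right)^{C}.$$

*To each $h:[n]\to[m]$ and each channel $\mathcal M$ from one player's $n$ systems to $\mathbb C^t$, one can assign a channel $\mathcal M_h$ from that player's $m$ systems to $\mathbb C^t$. For every channel $\mathcal M$ of Alice, every channel $\mathcal N$ of Bob, and every Hermitian $V$ of operator norm at most one, a uniformly random $h$ satisfies*

$$\mathbb E_h\left|\mathrm{tr}\,V(\mathcal M_h\otimes\mathcal N_h)(\psi^{\otimes m})-\mathrm{tr}\,V(\mathcal M\otimes\mathcal N)(\psi^{\otimes n})\right|\le\delta .$$

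Note that $\mathcal M_h$ depends on neither $\mathcal N$ nor $V$. We have not tried to optimize $C$.

### 1.1 Interactive Proofs with Noisy Entanglement

In a *nonlocal game* $\mathcal G$, a referee samples a pair of questions, sends one to each player, and accepts or rejects according to the questions and answers. Let $\mathrm{val}_n(\mathcal G)$ be the best acceptance probability for players who share $\psi^{\otimes n}$, and let $\mathrm{val}_\infty(\mathcal G)=\sup_n\mathrm{val}_n(\mathcal G)$.

**Theorem 1.3.** *If each player in $\mathcal G$ has at most $t$ possible answers and $m\ge m_0(t,\delta)$, then $\mathrm{val}_m(\mathcal G)\ge\mathrm{val}_\infty(\mathcal G)-\delta$.*

Qin and Yao [QY1] gave the first computable bound on $m$, for noisy states with maximally mixed marginals. For questions of polynomial length and answers of constant length, their bound gives an algorithm running in nondeterministic triply exponential time. Dong, Fu, Natarajan, Qin, Xu and Yao [DFN+] improved this to $\mathsf{NEXP}$. Their running time is at least exponential in $t$, which left open the power of noisy entanglement when answers have polynomial length.

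We settle this question. Let $\mathsf{MIP}^*_\psi$ be the class of languages with two-prover one-round proof systems in which the provers share arbitrarily many copies of $\psi$. The verifier is classical and runs in polynomial time, with completeness $2/3$ and soundness $1/3$. We allow $\psi$ to depend on the input length $\ell$, provided its entries can be computed to $k$ bits in time $\mathrm{poly}(\ell,k)$.

**Theorem 1.4.** *If $1/\lambda$ and $1/(1-\mu)$ are at most $\mathrm{poly}(\ell)$, then $\mathsf{MIP}^*_\psi=\mathsf{NEXP}$. In particular, this holds for EPR pairs depolarized at rate $\ell^{-c}$, for any constant $c>0$.*

Thus inverse-polynomial noise already reduces the power of these proof systems from $\mathsf{RE}$ to that of unentangled provers [BFL]. We do not treat protocols with more rounds or more provers.

### 1.2 State Transformation and Non-interactive Simulation

Theorem 1.2 gives concentration over $h$, so it also applies to tasks in which shared randomness is not free.

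**Corollary 1.5.** *If a state on $\mathbb C^t\otimes\mathbb C^t$ can be produced by local channels from some number of copies of a noisy state $\psi$, then it can be produced to within $\delta$ in trace norm from $\mathrm{poly}(t,1/\delta,1/\lambda,1/(1-\mu))$ copies.*

Hence the least error with which $\psi$ can be locally transformed into a given target can be approximated by exhaustive search. To our knowledge, for quantum sources this was known only when the marginals are maximally mixed [QY2].

For diagonal states the problem is the classical one of *non-interactive simulation* with private randomness. Its decidability was proved by Ghazi, Kamath and Sudan [GKS] for binary outputs and by De, Mossel and Neeman [DMN] in general. The best earlier sample bound we know of, due to Ghazi, Kamath and Raghavendra [GKR], is $\exp(\mathrm{poly}(t/\delta))$ for a fixed source.

## 2 Proof Outline

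### 2.1 Hashing Low-Degree Operators

The earlier works approximate a strategy by polynomials of degree $d$, set aside the influential coordinates, and apply an invariance principle to the others. This costs a factor $2^{O(d)}$, through hypercontractivity. The same factor appears in the generator of Meka and Zuckerman [MZ]. Kane and Meka [KM] removed it for Lipschitz tests. They observed that hashing into $\mathrm{poly}(d)$ buckets rarely sends two variables of a monomial to the same bucket, and that one can exploit this with no assumption on influences.

We follow this idea, and let each bucket be one copy of $\psi$. Write an operator as a polynomial $f(y_1,\dots,y_n)$, and replace it by

$$f(\xi_{h(1)}-\bar\xi,\dots,\xi_{h(n)}-\bar\xi),\qquad \bar\xi=\tfrac1m\textstyle\sum_b\xi_b .$$

Identifying the variables of a bucket goes back at least to Peres [Per], and the centered substitution resembles the bootstrap [Efr].

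A quantum system cannot be copied, so this substitution need not turn an isometry into an isometry. We show that it nearly preserves the relevant moments of order at most eight. This is enough to round the result to an isometry with the same statistics.

Here we depart from the hybrid argument of [KM]. Each moment is a polynomial $Q$ of degree $O(d)$ in the moments of a single copy. Hashing evaluates $Q$ at empirical moments, under a complex measure. We prove that $Q$ is bounded near the true moments and apply Markov's inequality for polynomials. Zhandry [Zha] used polynomial inequalities in a related way to analyze small-range oracles.

### 2.2 From Strategies to Low-Degree Operators

Approximating each of $t$ measurement operators separately would need degree $\mathrm{poly}(t)$. Instead we approximate one isometry that implements the whole channel. The output carries only $O(\log t)$ bits of information about the input. By a recoverability inequality, each sensitive coordinate loses some of this information to the noise. So the total influence is $O(\log t)$ for a fixed noise rate.

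We then truncate to low degree in a weighted $L_8$ norm. For this we use the analyticity of the noise operator, as Mendel and Naor [MN] and Eskenazis and Ivanisvili [EI] do on the hypercube. Hypercontractivity is not used anywhere.

## 3 Preliminaries

### 3.1 Weighted Norms

We write $\|\cdot\|_{S_p}$ for the Schatten norms. A *column* on $H$ is an operator $F:H\to\mathbb C^r\otimes H$, that is, a list of operators $F_a$ on $H$. It is an isometry if $F^\dagger F=\sum_aF_a^\dagger F_a=1$. Maps on operators act on columns entry by entry.

For an invertible state $\sigma$ on $H$ and $2\le p\le\infty$, put

$$\|F\|_p=\|F\sigma^{1/p}\|_{S_p}.$$

These norms increase with $p$, and they equal one for isometries. On $H^{\otimes n}$ we use the state $\sigma^{\otimes n}$, which we also write as $\sigma$ when the meaning is clear.

Consider families $F_z$ that are bounded and continuous on $0\le\mathrm{Re}\,z\le1$ and analytic inside. Let $M_0=\sup_{\mathrm{Re}\,z=0}\|F_z\|_\infty$ and $M_1=\sup_{\mathrm{Re}\,z=1}\|F_z\|_2$. The following is complex interpolation of Schatten classes, applied to $F_z\sigma^{z/2}$.

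**Fact 3.1** (See [Kos]). *For $0<\theta<1$, every such family satisfies $\|F_\theta\|_{2/\theta}\le M_0^{1-\theta}M_1^\theta$. Every column $F$ equals $F_\theta$ for some family with $M_0,M_1\le\|F\|_{2/\theta}$.*

We use three consequences, which are proved in the appendix.

**Lemma 3.2.**

1. *$\|F\|_8\le\|F\|_\infty^{3/4}\|F\|_2^{1/4}$.*
2. *If $\mathcal S$ is unital and completely positive, and $\mathrm{tr}\,\sigma'\mathcal S(X)=\mathrm{tr}\,\sigma X$ for all $X$, then $\|\mathcal SF\|_p\le\|F\|_p$. Here the left side is weighted by $\sigma'$.*
3. *For any bipartite state $\psi$, we have $\|(F\otimes G)\psi^{1/2}\|_{S_2}\le\|F\|_4\|G\|_4$, where the norms are weighted by the marginals.*

### 3.2 Degree and Noise

Let $\sigma\succeq\lambda$ be a state on $H$, so that $s:=(\dim H)^2-1<\lambda^{-2}$. Fix a basis $D_1,\dots,D_s$ of the traceless Hermitian operators that is orthonormal in $S_2$. Put $W_0=1$ and $W_v=D_v-\mathrm{tr}(\sigma D_v)1$.

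Expand an operator on $H^{\otimes n}$ in the basis $W_{v_1}\otimes\dots\otimes W_{v_n}$, and replace each basis element by the monomial $\prod_iy_{i,v_i}$, where $y_{i,0}=1$. The result is the *symbol* of the operator. It is a polynomial that is affine in each $y_i\in\mathbb R^s$. The *degree* of a column is the largest degree of the symbols of its entries. The homogeneous parts $F^{=k}$ are orthogonal for $\|\cdot\|_2$.

Let $E_i$ apply $X\mapsto\mathrm{tr}(\sigma X)1$ at site $i$. Its adjoint $R_i$ is the channel that replaces site $i$ by $\sigma$. Define

$$T_z=\prod_i\big(z\cdot\mathrm{id}+(1-z)E_i\big),\qquad \mathrm{Inf}(F)=\sum_i\|F-E_iF\|_2^2 .$$

Then $T_zF=\sum_kz^kF^{=k}$ and $\mathrm{Inf}(F)=\sum_kk\|F^{=k}\|_2^2$. The next lemma is Stein's interpolation argument [Ste]; see the appendix.

**Lemma 3.3.** *There is an absolute constant $\alpha\in(0,1)$ such that $\|T_zF\|_8\le\|F\|_8$ whenever $z=1-(1-\zeta)^\alpha$ with $|\zeta|<1$.*

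### 3.3 Fidelity and Recovery

Let $\mathsf F(\omega,\omega')=\|\sqrt\omega\sqrt{\omega'}\|_{S_1}$ be the fidelity and $\mathsf B=\sqrt{2-2\mathsf F}$ the Bures distance. This is a metric that channels do not increase, and $\mathsf B^2$ is jointly convex [Wat]. Hölder's inequality gives $\mathsf F^2\le\mathrm{tr}\sqrt\omega\sqrt{\omega'}$, and so

$$\|\sqrt\omega-\sqrt{\omega'}\|_{S_2}^2\le2\,\mathsf B(\omega,\omega')^2.\tag{3.1}$$

Let $D(\cdot\|\cdot)$ be the relative entropy, with natural logarithms. We use the universal recovery map of Junge et al., together with its stability under adding a side system.

**Theorem 3.4** ([JRS+]). *Let $\Psi$ be a channel and $\sigma'$ a state, with $\sigma'$ and $\Psi(\sigma')$ invertible. There is a channel $\mathcal R$ with $\mathcal R\Psi(\sigma')=\sigma'$ such that, for every invertible state $\pi$ of a side system and every joint state $\omega$,*

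$$D(\omega\,\|\,\sigma'\otimes\pi)-D\big((\Psi\otimes\mathrm{id})\omega\,\|\,\Psi(\sigma')\otimes\pi\big)\ge-2\ln\mathsf F\big(\omega,(\mathcal R\Psi\otimes\mathrm{id})\omega\big).$$

Since $-2\ln\mathsf F\ge2-2\mathsf F$, the right side is at least the squared Bures distance.

## 4 Hashing Low-Degree Operators

Let $\Omega=\{0,e_1,\dots,e_s\}\subseteq\mathbb R^s$. Every function on $\Omega^m$ has a unique extension that is affine in each argument. It therefore agrees with the symbol of a unique operator on $H^{\otimes m}$.

Given $h:[n]\to[m]$ and an operator $X$ on $H^{\otimes n}$ with symbol $f$, let $\Phi_hX$ be the operator on $H^{\otimes m}$ whose symbol on $\Omega^m$ is

$$\xi\mapsto f(\xi_{h(1)}-\bar\xi,\dots,\xi_{h(n)}-\bar\xi).$$

The $W_v$ are Hermitian, so $\Phi_h$ commutes with taking adjoints. We now describe the moments that it preserves.

**Definition 4.1.** *Let $p\le8$ be even, and let $(H_j,\sigma_j)$, $j\in[p]$, be spaces with states $\sigma_j\succeq\lambda$. Let $\phi(X_1,\dots,X_p)$ be a multilinear functional with $|\phi|\le\prod_j\|X_j\|_\infty$, which equals $\mathrm{tr}\,\sigma_jX_j$ whenever all the other arguments are $1$. A moment form is an expression*

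$$\Lambda(F_1,\dots,F_p)=\sum_{a_1,\dots,a_p}c(a)\,\phi^{\otimes n}\big(F_{1,a_1}^\dagger,F_{2,a_2},\dots,F_{p-1,a_{p-1}}^\dagger,F_{p,a_p}\big),$$

*with fixed coefficients $c(a)$, such that $|\Lambda(F_1,\dots,F_p)|\le\prod_j\|F_j\|_4$ for all $n\ge0$ and all columns $F_j$ on $H_j^{\otimes n}$.*

We need four examples. By Hölder's inequality,

$$\Lambda^{(2)}=\mathrm{tr}(\sigma F_1^\dagger F_2)\qquad\text{and}\qquad\Lambda^{(4)}=\mathrm{tr}(\sigma^{1/2}F_1^\dagger F_2\,\sigma^{1/2}F_3^\dagger F_4)$$

are moment forms. Next, let $V$ be a contraction acting on the column indices of both players. By Cauchy–Schwarz and Lemma 3.2(3),

$$\Lambda^V(F_1,F_2,G_1,G_2)=\mathrm{tr}\big[\psi^{\otimes n}(F_1\otimes G_1)^\dagger V(F_2\otimes G_2)\big]$$

is a moment form, with $\phi=\mathrm{tr}\,\psi(X_1X_2\otimes X_3X_4)$. Finally, the product of two copies of $\Lambda^V$ is a moment form with $p=8$.

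Call a column $F$ *$(d,\gamma)$-smooth* if $F=T_{1-\gamma}F'$ for some $F'$ of degree at most $d$ with $\|F'\|_8\le2$.

**Lemma 4.2** (Hashing lemma). *There is an absolute constant $C_1$ such that the following holds. Let $d\ge1$, let $\gamma,\varepsilon\in(0,1/2]$, and let $m\ge(d/(\gamma\lambda\varepsilon))^{C_1}$. Then for every moment form $\Lambda$ and all $(d,\gamma)$-smooth columns $F_1,\dots,F_p$,*

$$\big|\mathbb E_h\Lambda(\Phi_hF_1,\dots,\Phi_hF_p)-\Lambda(F_1,\dots,F_p)\big|\le\varepsilon .$$

*Proof.* We consider arrays indexed by $u\in\mathcal U=\prod_j\{0,\dots,s_j\}$ whose entry at $u=0$ is one. Note that $|\mathcal U|\le\lambda^{-2p}$. Let $|u|$ be the number of nonzero coordinates of $u$. The array

$$\kappa_u=\phi(W_{u_1},\dots,W_{u_p})$$

satisfies $|\kappa_u|\le2^p$, and $\kappa_u=0$ when $|u|=1$. The *moment array* of a real random vector $(y^1,\dots,y^p)$ has entries $\mathbb E\prod_jy^j_{u_j}$.

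Let $f_{j,a}$ be the symbol of $F_{j,a}$ for even $j$ and of $F_{j,a}^\dagger$ for odd $j$. Put

$$P(y)=\sum_ac(a)\prod_jf_{j,a_j}(y_1^j,\dots,y_n^j).$$

For arrays $\kappa^1,\dots,\kappa^n$, define $Q(\kappa^1,\dots,\kappa^n)$ by expanding $P$ and replacing $\prod_jy^j_{i,u_j}$ by $\kappa^i_u$ at each site $i$. This is linear in each array. For the moment arrays of independent random vectors, it equals $\mathbb EP$.

Write $Q(\kappa')=Q(\kappa',\dots,\kappa')$. Each monomial of $P$ involves at most $pd$ sites, so $Q(\kappa')$ is a polynomial of degree at most $pd$ in the entries of $\kappa'$. By construction, $Q(\kappa)=\Lambda(F_1,\dots,F_p)$.

We first express the hashed moment through $Q$. For $\xi=(\xi_b^j)\in(\prod_j\Omega_j)^m$, let $\hat\kappa(\xi)$ be the moment array of $(\xi_b^j-\bar\xi^j)_{j\in[p]}$ for a uniform $b\in[m]$. Its entries with $|u|=1$ vanish.

**Claim 4.3.** *There is a complex measure $\nu$ on $\prod_j\Omega_j$ with moment array $\kappa$ and total variation at most $(4/\lambda^2)^p$ such that*

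$$\mathbb E_h\Lambda(\Phi_hF_1,\dots,\Phi_hF_p)=\int Q(\hat\kappa(\xi))\,d\nu^{\otimes m}(\xi).$$

*Proof.* Put $\widehat W_{e_v}=W_v$ and $\widehat W_0=1-\sum_{v\ge1}W_v$. Let $\nu(x^1,\dots,x^p)=\phi(\widehat W_{x^1},\dots,\widehat W_{x^p})$. By multilinearity its moment array is $\kappa$, and in particular its total mass is one. The bound on its variation follows from $\sum_x\|\widehat W_x\|_\infty\le1+4s$.

The value of $\phi^{\otimes m}$ on any $p$ operators is the $\nu^{\otimes m}$-integral of the product of their symbols, since this holds for basis elements. So $\Lambda(\Phi_hF_1,\dots,\Phi_hF_p)$ is the integral of $P$ evaluated at $y_i^j=\xi^j_{h(i)}-\bar\xi^j$. For fixed $\xi$ and random $h$, the vectors $(y_i^j)_j$ are independent over $i$, each with moment array $\hat\kappa(\xi)$. Averaging over $h$ proves the claim. □

Next we show that $Q$ is bounded near $\kappa$, uniformly in $n$. Let $c_0=(\gamma\lambda^4)^p$.

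**Claim 4.4.** *If $\beta\in\mathbb R^{\mathcal U}$ is supported on $\{|u|\ge2\}$ and $\max_u|\beta_u|\le c_0$, then $|Q(\kappa+\beta)|\le2^p$.*

*Proof.* Write $F_j=T_{1-\gamma}F_j'$, and define $Q'$ from the $F'_j$ in the same way as $Q$. Then $Q(\kappa+\beta)$ is the value of $Q'$ at the array with entries $(1-\gamma)^{|u|}(\kappa_u+\beta_u)$. This array is the convex combination

$$\sum_{\emptyset\ne J\subseteq[p]}(1-\gamma)^{|J|}\gamma^{p-|J|}\,\kappa^{J}+\gamma^p\kappa^*.\tag{4.1}$$

Here $\kappa^J_u=\kappa_u$ if $u$ is supported in $J$, and $\kappa^J_u=0$ otherwise. The last array has $\kappa_0^*=1$ and $\kappa^*_u=\gamma^{-p}(1-\gamma)^{|u|}\beta_u$ for $u\ne0$.

The array $\kappa^*$ comes from a probability distribution. On $\prod_j\{\pm\lambda^2\}^{s_j}$, take the density

$$1+\sum_{|u|\ge2}\kappa_u^*\prod_{j:u_j\ne0}\frac{y^j_{u_j}}{\lambda^4}$$

with respect to the uniform distribution. It is nonnegative by the choice of $c_0$, and its moment array is $\kappa^*$. Every term of the sum involves at least two values of $j$, so each $y^j$ alone is uniform.

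For $y\in\{\pm\lambda^2\}^s$, the operator $\sigma_y=\sigma+\sum_vy_vD_v$ is a state, because $\lambda^2\sqrt s\le\lambda$. It satisfies $\mathrm{tr}\,\sigma_yW_v=y_v$. So substituting $y$ for a variable of a symbol is the same as applying the state $\sigma_y$ at that site.

Now expand (4.1) at every site. This writes $Q(\kappa+\beta)$ as a convex combination of terms. In each term, the sites of some set $I$ carry $\kappa^*$, and every other site $i$ carries some $\kappa^{J_i}$.

Fix a term, and draw $y_i$ for $i\in I$ independently from the distribution above. Obtain $F_j''(y^j)$ from $F'_j$ by applying the state $\sigma_{y_i^j}$ at each $i\in I$, and $E_i$ at each $i\notin I$ with $j\notin J_i$. The term equals $\mathbb E_y\Lambda(F_1''(y^1),\dots,F_p''(y^p))$, where $\Lambda$ is taken on the remaining $n-|I|$ sites. Since $p\le 8$, its absolute value is at most

$$\mathbb E_y\prod_j\|F''_j(y^j)\|_4\le\prod_j\Big(\mathbb E_{y^j}\|F_j''(y^j)\|_8^8\Big)^{1/8}.$$

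The map $F_j'\mapsto\bigoplus_{y^j}F_j''(y^j)$ is unital and completely positive. It preserves the state if $y^j$ is given the uniform distribution, because $\sigma_y$ averages to $\sigma$. By Lemma 3.2(2), the $j$th factor is at most $\|F_j'\|_8\le2$. □

It remains to combine the claims. Write $Q(\kappa+\beta)=Q(\kappa)+\sum_{r=1}^{pd}Q_r(\beta)$, where $Q_r$ is homogeneous of degree $r$ in the variables $\beta_u$ with $|u|\ge2$. By Markov's inequality for polynomials, each partial derivative increases the supremum on the box of Claim 4.4 by a factor of at most $(pd)^2/c_0$. So the absolute values of the coefficients of $Q_r$ sum to at most $2^pL^r$, where $L=|\mathcal U|(pd)^2/c_0$.

Consider the empirical deviations

$$\Delta_u(\xi)=\frac1m\sum_{b=1}^m\Big(\prod_j\xi^j_{b,u_j}-\kappa_u\Big),$$

where again $\xi^j_{b,0}=1$. The coordinates of the means $\bar\xi^j$ are the $\Delta_u$ with $|u|=1$. Expanding the centered products therefore shows that $\hat\kappa_u-\kappa_u$ is a polynomial in the $\Delta$'s. It has degree at most $p$ and no constant term, and the absolute values of its coefficients sum to at most an absolute constant $C_2$.

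We claim that for $\Theta=(1+2^p)(4/\lambda^2)^p$,

$$\Big|\int\Delta_{u^1}\cdots\Delta_{u^l}\,d\nu^{\otimes m}\Big|\le\Big(\frac{l\,\Theta}{\sqrt m}\Big)^l.\tag{4.2}$$

To see this, expand the product as an average over $(b_1,\dots,b_l)\in[m]^l$. A bucket that does not occur integrates to one. A bucket that occurs exactly once integrates to zero. At most $l^lm^{l/2}$ sequences remain, and each has an integral of absolute value at most $\Theta^l$.

The monomials of $Q_r(\hat\kappa-\kappa)$ have degree $l$ in the $\Delta$'s with $r\le l\le p^2d$. For $\sqrt m\ge p^2d\,\Theta$, Claim 4.3 and (4.2) thus bound the error in the lemma by

$$2^p\sum_{r\ge1}\Big(\frac{C_2L\,p^2d\,\Theta}{\sqrt m}\Big)^r.$$

This is at most $\varepsilon$ when $C_1$ is large enough. □

## 5 Short Outputs Have Low Degree

Let $K$ be an isometry with entries $K_{ca}$, where $c,a\in[t]$. It *implements* the channel that applies $K$ and keeps only the register $a$. The adjoint of this channel sends $|a\rangle\langle a'|$ to $\sum_cK_{ca}^\dagger K_{ca'}$. This section proves the following.

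**Lemma 5.1.** *For $\varepsilon\in(0,1/2]$ there are $d\ge1$ and $\gamma\in(0,1/2]$, with $d,1/\gamma\le\mathrm{poly}(\log t,1/\lambda,1/(1-\mu),1/\varepsilon)$, such that the following holds for all $n$. To each channel from one player's $n$ systems to $\mathbb C^t$, one can assign an isometry $K$ and a $(d,\gamma)$-smooth column $F$ with $\|F-K\|_8\le\varepsilon$. If both players replace their channels by those implemented by the assigned isometries, their joint output on $\psi^{\otimes n}$ changes by at most $\varepsilon$ in trace norm.*

### 5.1 Bounding the Total Influence

For a state $\omega$ on $\mathbb C^t\otimes H^{\otimes n}$, view $\sqrt\omega$ as a unit vector in $S_2(\mathbb C^t)\otimes S_2(H)^{\otimes n}$. Let $P_i$ be the orthogonal projection of the $i$th factor $S_2(H)$ onto $\sigma^{1/2}$, and put

$$\mathcal E(\omega)=\sum_i\|\sqrt\omega-P_i\sqrt\omega\|_{S_2}^2 .$$

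The next proof iterates a recovery map until it dominates the replacement channel. A similar device appears in [GJLL].

**Lemma 5.2.** *Let $\Psi$ be a channel from $H'$ to $H$ with $\Psi(\sigma')=\sigma$, where $\sigma,\sigma'\succeq\lambda$. Suppose that $\rho<1$ and that $\|\Psi^*X\|_2\le\rho\|X\|_2$ whenever $\mathrm{tr}\,\sigma X=0$. Let $\omega^0$ be a state on $\mathbb C^t\otimes H'^{\otimes n}$ with marginal $\sigma'^{\otimes n}$, and let $\omega=(\mathrm{id}\otimes\Psi^{\otimes n})\omega^0$. Then*

$$\mathcal E(\omega)\le48k^2\ln t,\qquad\text{where } k=\Big\lceil\frac{4\ln(2/\lambda)}{1-\rho}\Big\rceil .$$

*Proof.* Take $\mathcal R$ from Theorem 3.4, and let $\Gamma=\mathcal R\Psi$. Let $R'$ be the channel that replaces its input by $\sigma'$.

The map $\mathcal R^*$ preserves means and does not increase $\|\cdot\|_2$. Hence $\Gamma^*=\Psi^*\mathcal R^*$ contracts operators of mean zero by a factor $\rho$, and

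$$\|(\Gamma^*)^kX-\mathrm{tr}(\sigma'X)1\|_\infty\le\lambda^{-1/2}\rho^k\|X\|_\infty .$$

Summing over matrix units, the Choi matrices of $(\Gamma^*)^k$ and $R'^*$ differ in operator norm by at most $\lambda^{-5/2}\rho^k\le\lambda/2$. The Choi matrix of $R'^*$ is $\sigma'^{\mathsf T}\otimes1\succeq\lambda$. So $\Gamma^k=\frac12R'+\frac12\Gamma'$ for some channel $\Gamma'$. This channel fixes $\sigma'$, so $\Gamma'R'=R'$.

Let $\chi$ be any state of one site and a side system. The triangle inequality and monotonicity give $\mathsf B(\chi,\Gamma^k\chi)\le k\,\mathsf B(\chi,\Gamma\chi)$. Joint convexity gives $\mathsf B(\Gamma^k\chi,R'\chi)^2\le\frac12\mathsf B(\chi,R'\chi)^2$. Since $(1-1/\sqrt2)^{-2}<12$, these imply

$$\mathsf B(\chi,R'\chi)^2\le12k^2\,\mathsf B(\chi,\Gamma\chi)^2.\tag{5.1}$$

Let $\omega^i$ be the result of applying $\Psi$ to the first $i$ sites of $\omega^0$. Let $\mathsf D_i$ be its relative entropy with respect to $\frac1t1\otimes\sigma^{\otimes i}\otimes\sigma'^{\otimes(n-i)}$. Then $\mathsf D_n\ge0$, and $\mathsf D_0\le2\ln t$ by the Araki–Lieb inequality. Theorem 3.4 at site $i$, followed by (5.1), gives

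$$\mathsf B(\omega^{i-1},R'_i\omega^{i-1})^2\le12k^2(\mathsf D_{i-1}-\mathsf D_i).$$

Applying $\Psi$ at the sites $i,\dots,n$ gives the same bound for $\mathsf B(\omega,R_i\omega)^2$. Finally, $\sqrt{R_i\omega}$ lies in the range of $P_i$. So by (3.1), the $i$th term of $\mathcal E(\omega)$ is at most $2\,\mathsf B(\omega,R_i\omega)^2$. Summing over $i$ proves the lemma. □

We use the lemma twice. The first use shows that a player can add a little noise to the input without much effect on the joint output.

**Claim 5.3.** *Let $\omega$ be the joint state of Bob's output and Alice's $n$ systems, after Bob applies a channel with output $\mathbb C^t$ to $\psi^{\otimes n}$. For $\eta\in(0,1)$,*

$$\|\omega-T_{1-\eta}^*\omega\|_{S_1}=O\Big(\frac{\ln(2/\lambda)}{1-\mu}\sqrt{\eta\ln t}\Big).$$

*The same holds with the players exchanged.*

*Proof.* Take transposes in an eigenbasis of $\sigma_B$, and define

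$$\Psi(\chi)=\mathrm{tr}_B\big[\psi\,(1\otimes\sigma_B^{-1/2}\chi^{\mathsf T}\sigma_B^{-1/2})\big].$$

This is a channel with $\Psi(\sigma_B)=\sigma_A$. Applying it to the first half of the purification $\sum_k\sigma_B^{1/2}|k\rangle\otimes|k\rangle$ gives $\psi$. Thus $\omega$ has the form required in Lemma 5.2, with $\sigma'=\sigma_B$.

We check that one can take $\rho=\mu$. Let $\mathrm{tr}\,\sigma_AX=0$ and $Z=\Psi^*X$, and define $Y$ by $\sigma_B^{1/2}Y^{\mathsf T}=Z\sigma_B^{1/2}$. Then $\mathrm{tr}\,\sigma_BY=0$ and $\|Y\|_2=\|Z\|_2$. Moreover,

$$\|Z\|_2^2=\mathrm{tr}\big(Z^\dagger\sigma_B^{1/2}Y^{\mathsf T}\sigma_B^{1/2}\big)=\mathrm{tr}\,\psi(X^\dagger\otimes Y)\le\mu\|X\|_2\|Z\|_2 .$$

Now for $S\subseteq[n]$, let $w=\prod_{i\in S}P_i\sqrt\omega$. The operator $ww^\dagger$ is fixed by $R_S=\prod_{i\in S}R_i$, and $\|\omega-ww^\dagger\|_{S_1}\le2\|\sqrt\omega-w\|_{S_2}$. The $P_i$ are commuting projections, so

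$$\|\omega-R_S\omega\|_{S_1}\le4\Big(\sum_{i\in S}\|\sqrt\omega-P_i\sqrt\omega\|_{S_2}^2\Big)^{1/2}.$$

The channel $T_{1-\eta}^*$ is the average of $R_S$ over sets that contain each site independently with probability $\eta$. Hence $\|\omega-T^*_{1-\eta}\omega\|_{S_1}\le4\sqrt{\eta\,\mathcal E(\omega)}$, and Lemma 5.2 finishes the proof. □

The second use shows that, once this noise is added, the channel has an implementation of small total influence.

**Claim 5.4.** *For every channel $\mathcal M$ from $H^{\otimes n}$ to $\mathbb C^t$, the channel $\mathcal M\circ T_{1-\eta}^*$ is implemented by an isometry $K$ with $\mathrm{Inf}(K)=O(\eta^{-2}\ln^2(2/\lambda)\ln t)$.*

*Proof.* Define block matrices

$$\omega^0=\big(\sigma^{1/2}\mathcal M^*(|a\rangle\langle a'|)\sigma^{1/2}\big)_{a,a'},\qquad\omega=\big(\sigma^{1/2}\,T_{1-\eta}\mathcal M^*(|a\rangle\langle a'|)\,\sigma^{1/2}\big)_{a,a'}.$$

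Both are states with marginal $\sigma^{\otimes n}$. We have $\omega=(\mathrm{id}\otimes\Psi^{\otimes n})\omega^0$ for the channel $\Psi(\chi)=(1-\eta)\chi+\eta\,\mathrm{tr}(\chi)\sigma$. So Lemma 5.2 applies with $\rho=1-\eta$.

Let $K_{ca}=(\sqrt\omega)_{ca}\,\sigma^{-1/2}$. Then $\sum_cK_{ca}^\dagger K_{ca'}=T_{1-\eta}\mathcal M^*(|a\rangle\langle a'|)$. Thus $K$ is an isometry, and it implements the required channel. Right multiplication by $\sigma^{1/2}$ turns $K$ into $\sqrt\omega$ and $E_i$ into $P_i$. Therefore $\mathrm{Inf}(K)=\mathcal E(\omega)$. □

### 5.2 Truncation

**Claim 5.5.** *For $I\ge1$ and $\varepsilon\in(0,1/2]$ there are $d,1/\gamma\le(I/\varepsilon)^{O(1)}$ such that every isometry $K$ with $\mathrm{Inf}(K)\le I$ satisfies $\|F-K\|_8\le\varepsilon$ for some $(d,\gamma)$-smooth $F$.*

*Proof.* Let $\gamma=(\varepsilon/8)^8/I$ and $T=T_{1-\gamma}$. Then $\|K-TK\|_2^2\le\gamma I$ and $\|K-TK\|_\infty\le2$. By Lemma 3.2(1), $\|K-TK\|_8\le\varepsilon/4$.

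Let $z(\zeta)=1-(1-\zeta)^\alpha$, and expand $T_{z(\zeta)}K=\sum_{l\ge0}\zeta^lG_l$ in the unit disc. Lemma 3.3 and Cauchy's estimate give $\|G_l\|_8\le1$. Since $z(0)=0$, the column $G_l$ has degree at most $l$.

Put $g=\gamma^{1/\alpha}$, so that $z(1-g)=1-\gamma$. Let $d=\lceil g^{-1}\ln(2/(g\varepsilon))\rceil$ and $F'=\sum_{l\le d}(1-g)^lG_l$. Then

$$\|F'-TK\|_8\le(1-g)^d/g\le\varepsilon/2,$$

and in particular $\|F'\|_8\le2$. So $F=TF'$ is $(d,\gamma)$-smooth, and

$$\|F-K\|_8\le\|F'-TK\|_8+2\|TK-K\|_8\le\varepsilon.\qquad\square$$

*Proof of Lemma 5.1.* Choose $\eta$ so that the bound of Claim 5.3 is at most $\varepsilon/2$. We can take $1/\eta$ polynomial in the stated parameters. Precede Alice's channel by $T^*_{1-\eta}$, and then do the same for Bob. By Claim 5.3, each step changes the output by at most $\varepsilon/2$. Claims 5.4 and 5.5 now provide $K$ and $F$ for each channel separately. □

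## 6 Reducing the Number of Copies

### 6.1 Rounding to an Isometry

We measure how far a column $A$ is from being an isometry by

$$\mathrm{def}(A)=\|\sigma^{1/4}(A^\dagger A-1)\sigma^{1/4}\|_{S_2}^2=\Lambda^{(4)}(A,A,A,A)-2\Lambda^{(2)}(A,A)+1.\tag{6.1}$$

The next claim follows from an inequality of Kittaneh [Kit], whose short proof we include.

**Claim 6.1.** *For every column $A$ there is an isometry $U$ of the same shape with $\|A-U\|_4^4\le\mathrm{def}(A)$.*

*Proof.* Take a polar decomposition $A\sigma^{1/4}=UX$, with $U$ an isometry and $X\succeq0$. Let $Y=\sigma^{1/4}$. Then $\|A-U\|_4=\|X-Y\|_{S_4}$ and $\mathrm{def}(A)=\|X^2-Y^2\|_{S_2}^2$.

If $v$ is a unit eigenvector of $X-Y$ with eigenvalue $\tau$, then

$$|\langle v,(X^2-Y^2)v\rangle|=|\tau|\,\langle v,(X+Y)v\rangle\ge\tau^2.$$

Squaring and summing over an orthonormal eigenbasis proves the claim. □

### 6.2 The New Strategy

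*Proof of Theorem 1.2.* Let $\varepsilon=c\delta^2$ for a small absolute constant $c$, and take $d,\gamma$ from Lemma 5.1. If $C$ is large enough, Lemma 4.2 holds with error $\varepsilon^2$ for every $m\ge m_0(t,\delta)$.

Given $\mathcal M$, take $K$ and $F$ from Lemma 5.1. Let $K_h$ be the isometry that Claim 6.1 gives for $\Phi_hF$, and let $\mathcal M_h$ be the channel that it implements. Let $L,G,L_h$ be the corresponding columns for Bob's channel $\mathcal N$.

We first bound the rounding error. Since $K^\dagger K=1$, Hölder's inequality gives

$$\mathrm{def}(F)^{1/2}\le\|F-K\|_4\,(\|F\|_4+\|K\|_4)\le3\varepsilon.$$

By (6.1) and Lemma 4.2, $\mathbb E_h\,\mathrm{def}(\Phi_hF)\le12\varepsilon^2$. The same holds for $G$. So the quantity

$$r_h=\|\Phi_hF-K_h\|_4+\|\Phi_hG-L_h\|_4$$

satisfies $\mathbb E_hr_h=O(\sqrt\varepsilon)$.

Now fix $V$, acting on the two output registers, and define the real numbers

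$$\begin{aligned}Y&=\Lambda^V(K,K,L,L),&Z&=\Lambda^V(F,F,G,G),\\ Y_h&=\Lambda^V(K_h,K_h,L_h,L_h),&Z_h&=\Lambda^V(\Phi_hF,\Phi_hF,\Phi_hG,\Phi_hG).\end{aligned}$$

Here $Y_h$ is the expectation of $V$ in the new output. By Lemma 5.1, $Y$ is within $\varepsilon$ of its expectation in the original output.

Changing one argument at a time gives $|Z-Y|=O(\varepsilon)$. In the same way, $|Z_h-Y_h|=O(r_h)$ when $r_h\le1$. When $r_h>1$, we have $|Y_h-Y|\le2<2r_h$. So in every case

$$|Y_h-Y|\le O(r_h)+|Z_h-Z|+O(\varepsilon).$$

Apply Lemma 4.2 to $\Lambda^V$, and to the product of two copies of it. This gives $|\mathbb EZ_h-Z|\le\varepsilon^2$ and $|\mathbb EZ_h^2-Z^2|\le\varepsilon^2$. As $Z=O(1)$, it follows that $\mathbb E(Z_h-Z)^2=O(\varepsilon^2)$.

Therefore $\mathbb E_h|Y_h-Y|=O(\sqrt\varepsilon)$, and the theorem follows for $c$ small enough. □

### 6.3 Applications

*Proof of Theorem 1.3.* Fix a strategy that uses $n$ copies, and view its measurements as channels. Transform all of them by Theorem 1.2 with the same $h$, and measure the outputs in the standard basis. For each pair of questions, the referee's decision is a diagonal contraction $V$. So the expected loss over $h$ and the questions is at most $\delta$, and some fixed $h$ loses at most $\delta$. Taking the supremum over $n$ and over strategies proves the theorem. □

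*Proof of Theorem 1.4.* On an input of length $\ell$, the verifier defines a game with $2^{\mathrm{poly}(\ell)}$ questions and $t=2^{\mathrm{poly}(\ell)}$ answers. By Theorem 1.3, there is an $m=\mathrm{poly}(\ell)$ with $\mathrm{val}_m\ge0.65$ on yes-instances. On no-instances, $\mathrm{val}_m\le1/3$. Each prover's space has dimension at most $\lambda^{-m}=2^{\mathrm{poly}(\ell)}$.

A nondeterministic machine guesses a measurement for every question, with entries of $\mathrm{poly}(\ell)$ bits. It checks positivity and normalization exactly. It then computes the acceptance probability to within $0.01$, and accepts if the result exceeds $1/2$. This takes time $2^{\mathrm{poly}(\ell)}$, and no-instances are always rejected.

For a yes-instance, start from an optimal strategy and mix each measurement with a uniformly random answer, with weight $0.01$. Every measurement operator is then at least $1/(100t)$. Round all but one operator of each measurement to sufficiently many bits, and define the last by subtraction. Polynomially many bits keep the operators positive and the value above $0.6$. Hence $\mathsf{MIP}^*_\psi\subseteq\mathsf{NEXP}$.

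The reverse inclusion is known. Every language in $\mathsf{NEXP}$ has a two-prover one-round proof system whose honest provers use no entanglement and which is sound against arbitrary entanglement [IV, JNV+2]; see also [DFN+]. □

*Proof of Corollary 1.5.* Apply Theorem 1.2 with error $\delta/(2t^4)$ to the real and imaginary parts of each of the $t^4$ entries of the output state. The trace norm of a matrix is at most the sum of the absolute values of its entries. So the expected error in trace norm is at most $\delta$, and some $h$ has error at most $\delta$. □

## A Missing Proofs

*Proof of Lemma 3.2.* For (1), apply Fact 3.1 to a constant family with $\theta=1/4$.

For (2), the Kadison–Schwarz inequality gives $(\mathcal SF)^\dagger(\mathcal SF)\preceq\mathcal S(F^\dagger F)$. This proves the cases $p=2$ and $p=\infty$. For other $p$, take the family $F_z$ that Fact 3.1 provides for $\theta=2/p$, and apply the first part of that fact to $\mathcal SF_z$.

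For (3), the square of the left side is $\mathrm{tr}\,\psi(F^\dagger F\otimes G^\dagger G)$. So the left side is at most $\|F\|_\infty\|G\|_2$, and also at most $\|F\|_2\|G\|_\infty$. Take families $F_z,G_z$ for $\theta=1/2$. Then $\|(F_z\otimes G_{1-z})\psi^{1/2}\|_{S_2}\le\|F\|_4\|G\|_4$ on both edges of the strip. By the three-lines theorem, the same bound holds at $z=1/2$. □

*Proof of Lemma 3.3.* The map $T_z$ contracts $\|\cdot\|_2$ for $|z|\le1$, by orthogonality. For $z\in[0,1]$ it contracts every $\|\cdot\|_p$, by Lemma 3.2(2).

Fix $r>0$ and $|\varphi|\le\pi/2$, and take a family $F_w$ for $F$ with $\theta=1/4$. Consider the family $w\mapsto T_{\exp(-re^{i\varphi w})}F_w$. The noise parameter lies in the closed unit disc throughout the strip, and it lies in $[0,1]$ when $\mathrm{Re}\,w=0$. By Fact 3.1, $T_{\exp(-re^{i\varphi/4})}$ contracts $\|\cdot\|_8$. In other words, $T_z$ contracts $\|\cdot\|_8$ whenever $z=0$ or

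$$|\arg z|\le\tan(\pi/8)\,\ln(1/|z|).\tag{A.1}$$

This covers all $z$ with $|z|\le e^{-8}$.

A point $z=1-(1-\zeta)^\alpha$ with $|\zeta|<1$ has the form $1-\varrho e^{i\vartheta}$, where $0<\varrho\le2^\alpha$ and $|\vartheta|\le\alpha\pi/2$. So $|\mathrm{Im}\,z|\le2\alpha\varrho$ and $\mathrm{Re}\,z\ge1-2^\alpha$. If $|z|>e^{-8}$ and $\alpha$ is small, these bounds force $\mathrm{Re}\,z\ge e^{-8}/2$, and hence $|\arg z|\le4e^8\alpha\varrho$. On the other hand, for small $\alpha$,

$$\ln\frac1{|z|}\ge\frac{1-|z|^2}2=\frac{\varrho\,(2\cos\vartheta-\varrho)}2\ge\frac\varrho4 .$$

Thus (A.1) holds when $\alpha$ is a small enough absolute constant. □
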